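# The Dirichlet problem for the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove short-time existence and uniqueness for the Ricci flow on a compact $n$-manifold with boundary when the full induced metric on the boundary is prescribed. The initial boundary is assumed strictly $(n-2)$-convex, and no higher compatibility conditions are needed. Some convexity hypothesis is necessary: if the boundary is strictly $(n-2)$-concave at one point, generic smooth data admit no solution. For prescribed conformal class and mean curvature, the same method gives uniqueness without higher compatibility conditions.

## 1. Introduction

Let $M$ be a compact smooth manifold of dimension $n\ge3$ with boundary $\Sigma\neq\emptyset$. For a metric $g$, let $g^\top$ be the induced metric on $\Sigma$ and $\nu$ the outward unit normal. Put
$$A(X,Y)=g(\nabla_X\nu,Y),\qquad H=\operatorname{tr}A,\qquad \Pi=Hg^\top-A .$$
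The eigenvalues of $\Pi$ are the sums of $n-2$ of the $n-1$ principal curvatures. Thus strict convexity implies $\Pi>0$, and the two are equivalent when $n=3$.

Given a smooth metric $g_0$ on $M$ and a smooth family $\gamma(t)$, $0\le t\le1$, of metrics on $\Sigma$ with $\gamma(0)=g_0^\top$, we study the Dirichlet problem
$$\partial_tg=-2\operatorname{Ric}_g,\qquad g(0)=g_0,\qquad g(t)^\top=\gamma(t).\tag{D}$$

### Previous results

Shen [Sh] proved short-time existence of the Ricci flow for umbilic boundaries. Pulemotov [Pu, Theorem 3.1] treated initial metrics with constant boundary mean curvature $H_0$, under the condition $H=\mu(t)H_0$. In his introduction he singled out (D), with $\gamma\equiv g_0^\top$, as a natural problem for which short-time existence was unknown.

The strongest general result with prescribed boundary data is due to Gianniotis [Gi]. He proved existence for arbitrary $g_0$ with the *conformal class* of $g^\top$ and the mean curvature prescribed. His uniqueness theorem [Gi, Theorem 1.3] concerns solutions that are $C^3$, in the parabolic sense, up to the corner $\Sigma\times\{0\}$. This forces higher compatibility conditions on the data. Chow [Ch] constructed a flow from arbitrary $g_0$ whose boundary is instantly totally geodesic. Jouttijärvi [J] studied further boundary conditions that satisfy the complementing condition.

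Problem (D) has been used in physics for symmetric metrics [HW]. The obstacle to a general theory is that Dirichlet data violate the complementing condition, as Anderson [And] showed for Einstein metrics. Definiteness of $\Pi$ is known to restore the Fredholm property in that setting; see [Wi, AA]. An and Anderson [AA] used a Lorentzian version of this condition, the Gauss equation and the Nash–Moser theorem to solve the Dirichlet problem for the hyperbolic Einstein equations. To my knowledge, (D) has remained open.

### New results

Fix $p>n+2$. A *strong solution* on $[0,T]$ is a family of metrics $g\in W^{2,1}_p(M\times(0,T))$ that satisfies the flow equation almost everywhere. Here $W^{2,1}_p$ means two space derivatives and one time derivative in $L^p$. Such a $g$ and its first space derivatives are continuous on $M\times[0,T]$, so the initial and boundary conditions make classical sense.

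**Theorem A.** *Suppose $\Pi(g_0)>0$ on $\Sigma$. For every smooth $\gamma$ with $\gamma(0)=g_0^\top$ there is $T>0$ such that (D) has exactly one strong solution $g$ on $[0,T]$. It is smooth on $(M\setminus\Sigma)\times[0,T]$. Moreover, there is a time-independent diffeomorphism $\chi$ of class $W^3_p\subset C^2$, fixing $\Sigma$ pointwise, such that $\chi^*g$ is smooth on $M\times(0,T]$.*

The same kind of change of coordinates is needed in [Gi] to obtain smoothness up to $\Sigma$.

For the Einstein equations either sign of $\Pi$ is allowed. For the Ricci flow the sign matters.

**Theorem B.** *Let $p>n+4$, and give all spaces of data the $C^\infty$ topology.*

1. *Suppose $\Pi(g_0)$ is negative definite at some point. Then for a residual set of families $\gamma$ with $\gamma(0)=g_0^\top$, problem (D) has no strong solution on any time interval.*
2. *In the open set of metrics $g_0$ for which $\Pi(g_0)$ is negative definite somewhere, a residual subset admits no strong solution with $g(t)^\top\equiv g_0^\top$ on any time interval.*

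So Pulemotov's question has a positive answer for strictly convex boundaries and a negative answer in general. I do not settle the remaining case, where $\Pi$ is neither positive definite everywhere nor negative definite anywhere.

The method also sharpens the mean curvature theorems of [Pu] and [Gi].

**Theorem C.** *Let $g_0$ be any smooth metric. Let $\gamma$ be as above, and let $\eta$ be a smooth function on $\Sigma\times[0,1]$ with $\eta(\cdot,0)=H_{g_0}$. For some $T>0$ there is exactly one strong solution on $[0,T]$ with $g(0)=g_0$, with $g(t)^\top$ conformal to $\gamma(t)$, and with $H_g=\eta$. It has the regularity stated in Theorem A.*

Existence under these boundary conditions is due to Gianniotis. What is new in Theorem C is existence and uniqueness in one class, with no higher compatibility conditions.

### Method

In DeTurck's gauge [DeT], the DeTurck field $W$ must vanish on $\Sigma$. We impose only the tangential part of this condition. We replace the normal part by the Gauss equation, read as an evolution equation on $\Sigma$. We also treat $W$ as an independent unknown, since it satisfies its own heat equation.

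The resulting system loses no derivatives. Its linearization reduces to $\partial_t+K$ on $\Sigma$, where $K$ has principal symbol $2\Pi(\xi,\xi)/|\xi|$. This is forward parabolic if $\Pi>0$ and backward parabolic if $\Pi<0$.

The $L^p$ fixed point scheme follows [We, Pu, Gi]. The space for the boundary unknown is modelled on the theory of dynamic boundary conditions [DPZ].

## 2. An auxiliary system

Let $D$ and $N$ be the connection and outward unit normal of $g_0$. Let $r\ge0$ be a defining function of $\Sigma$. For a metric $g$ with connection $\nabla$, set
$$S=\nabla-D,\qquad W=W(g)=g^{ij}S_{ij},\qquad \ell(g)=\log\big(|dr|_{g_0}^2/|dr|_g^2\big).$$
On $\Sigma$ the function $\ell$ does not depend on $r$. The two unit conormals differ by the factor $e^{\ell/2}$, so
$$A_g=e^{\ell/2}\big(A_{g_0}-g_0(S(\cdot,\cdot),N)\big).\tag{2.1}$$

The Ricci–DeTurck equation is
$$\partial_tg=-2\operatorname{Ric}_g+\mathcal L_Wg.\tag{2.2}$$
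In coordinates it has the form $\partial_tg=g^{ij}\partial_i\partial_jg+Q(x,g,\partial g)$ with $Q$ smooth.

Write $\beta_g=\operatorname{div}_g-\frac12d\operatorname{tr}_g$ and $\dot g^{ij}=g^{ik}g^{jl}\partial_tg_{kl}$. For any smooth family of metrics, the variation formula for the connection gives
$$\partial_tW=(\beta_g\partial_tg)^\sharp-\dot g^{ij}S_{ij}.\tag{2.3}$$
Now $\beta_g\operatorname{Ric}_g=0$ and $(\beta_g\mathcal L_Wg)^\sharp=\Delta_gW+\operatorname{Ric}_g(W)$. Hence smooth solutions of (2.2) satisfy
$$\partial_tW=\Delta_gW+\operatorname{Ric}_g(W)-\dot g^{ij}S_{ij}.\tag{2.4}$$

On a level set of $r$ near $\Sigma$, apply $k\mapsto k(\nu,\nu)-\operatorname{tr}_{g^\top}k^\top$ to (2.2). We have $(\partial_tg)(\nu,\nu)=\partial_t\ell$, and the Gauss equation reads
$$R_g-2\operatorname{Ric}_g(\nu,\nu)=R_{g^\top}-H^2+|A|^2 .$$
We obtain
$$\partial_t\ell+2(H^2-|A|^2)-2g(\nabla_\nu W,\nu)+2\operatorname{div}^\top W=2R_{g^\top}+\operatorname{tr}_{g^\top}\partial_tg^\top,\tag{2.5}$$
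where $\operatorname{div}^\top W$ is the trace of $\nabla W$ over the level set.

Our unknown is $z=(h,V,u)$. Here $h$ is a symmetric 2-tensor, $V$ is a vector field vanishing on $\Sigma$, and $u$ is a function on $\Sigma$. All three vanish at $t=0$. With $g=g_0+h$, define $\mathcal F(g_0,z)=(F_1,\dots,F_6)$ by
$$\begin{aligned}
F_1&=\partial_tg+2\operatorname{Ric}_g-\mathcal L_{W(g)}g &&\text{on }M,\\
F_2&=\partial_tV-\Delta_gV-\operatorname{Ric}_g(V)+\dot g^{ij}S_{ij}&&\text{on }M,\\
F_3&=h^\top,\qquad F_4=\ell(g)-u,\qquad F_5=g(W(g),\cdot)|_{T\Sigma}&&\text{on }\Sigma,\\
F_6&=\partial_tu+2(H_g^2-|A_g|^2)-2g(\nabla_\nu V,\nu)&&\text{on }\Sigma.
\end{aligned}$$
The auxiliary system is
$$\mathcal F(g_0,z)=y_\gamma:=\big(0,\,0,\,\gamma-\gamma(0),\,0,\,0,\,2R_\gamma+\operatorname{tr}_\gamma\partial_t\gamma\big).\tag{2.6}$$

## 3. Function spaces

Put $s=1-1/p$. Fix $0<\delta<\frac12(1-\frac{n+2}p)$, with $\delta>1/p$ if $p>n+4$. For $0<T\le1$ we use the following spaces of sections, suppressing the bundles:
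$$\begin{aligned}
\mathbb L_T&=L^p(M\times(0,T)),&\mathbb E_T&=\{f\in W^{2,1}_p(M\times(0,T)):f(0)=0\},\\
\mathbb G_T&=L^p(0,T;W^s_p(\Sigma)),&\mathbb U_T&=\{u\in L^p(0,T;W_p^{1+s}(\Sigma)):\partial_tu\in\mathbb G_T,\ u(0)=0\}.
\end{aligned}$$
They carry their usual integral norms. Let $\mathbb B^0_T$ and $\mathbb B^1_T$ consist of the restrictions to $(0,T)$ of those elements of
$$W_p^{1+s,(1+s)/2}(\Sigma\times(0,2))\quad\text{and}\quad W_p^{s,s/2}(\Sigma\times(0,2)),$$
respectively, that vanish at $t=0$. We give them the quotient norms.

Elements of $\mathbb E_T$ and $\mathbb U_T$ extend to $(0,2)$ by even reflection at $t=T$ and by zero for $t>2T$. This at most doubles their norms. Hence the embedding and trace theorems [LSU, Ch. II, Lemmas 3.3 and 3.4] hold with constants independent of $T$. In particular, for $f\in\mathbb E_T$ both $f$ and $Df$ lie in $C^{2\delta,\delta}$, and
$$\sup(|f|+|Df|)\le CT^\delta\|f\|_{\mathbb E_T},\qquad \|f|_\Sigma\|_{\mathbb B^0_T}+\|Df|_\Sigma\|_{\mathbb B^1_T}\le C\|f\|_{\mathbb E_T}.\tag{3.1}$$
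The inclusions $\mathbb U_T\subset\mathbb B^0_T\subset\mathbb B^1_T\subset\mathbb G_T$ are also uniformly bounded. Set
$$\mathbb X_T=\{(h,V,u)\in\mathbb E_T\times\mathbb E_T\times\mathbb U_T:V|_\Sigma=0\},$$
$$\mathbb Y_T=\mathbb L_T\times\mathbb L_T\times\mathbb B^0_T\times\mathbb B^0_T\times\mathbb B^1_T\times\mathbb G_T.$$

**Lemma 1.** *Let $g_*$ be a smooth metric. For small $\varepsilon$ and $T$, the map $\mathcal F$ is smooth from $\{\|g_0-g_*\|_{C^2}<\varepsilon,\ \|z\|_{\mathbb X_T}<2\}$ to $\mathbb Y_T$. Each of its derivatives is bounded there, uniformly in $T$, and*
$$\|D_z\mathcal F(g_0,z)-D_z\mathcal F(g_*,0)\|\le C\big(T^\delta+\|g_0-g_*\|_{C^2}\big).\tag{3.2}$$

*Proof.* By (3.1), $g$ is uniformly positive definite. The unknown $u$ enters linearly, and $F_3$ is linear.

The maps $F_1,F_2$ are affine in the top derivatives $\partial_t(h,V)$ and $\partial^2(h,V)$. Their coefficients are smooth functions of the 2-jet of $g_0$ and the spatial 1-jet of $(h,V)$, and these jets are controlled in $C^0$. So $F_1,F_2$ are smooth with bounded derivatives. In each term of $D_z^2F_i(w,w')$, at least one of $w,w'$ enters only through its spatial 1-jet. Thus (3.1) gives $\|D_z^2F_i\|\le CT^\delta$.

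For the other components, extend $z$ to $(0,2)$ by reflection. Then $F_4+u$ is the trace of a smooth function of $(g_0,h)\in W^{2,1}_p$. The maps $F_5$ and $F_6-\partial_tu$ are smooth functions of the boundary values of the 1-jets of $g_0,h,V$, and these lie in $W_p^{s,s/2}$.

Both spaces are Banach algebras, since $p>n+2$. The Leibniz rule and the difference form of the fractional norm give
$$\|ff'\|\le C\big(|f|_*\|f'\|+\|f\|\,|f'|_*\big).$$
Here $|f|_*=\sup(|f|+|Df|)$ in the first algebra and $|f|_*=\sup|f|$ in the second. For the same reasons, composition with a smooth function is bounded on bounded sets. By Taylor's formula it is then a smooth map. The product estimate and (3.1) again give $\|D_z^2F_i\|\le CT^\delta$.

Finally, $F_4$ and $F_5$ vanish at $t=0$. The mean value theorem gives (3.2). ∎

## 4. The linear problem

Let $g_0$ be smooth and $L=D_z\mathcal F(g_0,0)$. In this section all geometric quantities refer to $g_0$, and $\Delta_L$ is the Lichnerowicz Laplacian. For $w=(h,V,u)$,
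$$\begin{aligned}Lw=\big(&\partial_th-\Delta_Lh,\ \ \partial_tV-\Delta V-\operatorname{Ric}(V),\ \ h^\top,\ \ h(N,N)-u,\\ &(\beta h)^\top,\ \ \partial_tu+Bh-2\langle D_NV,N\rangle\big),\end{aligned}$$
where $B$ is the linearization of $2(H^2-|A|^2)$. By (2.1), the linearization of $A_{ab}$ is $\frac12(D_Nh_{ab}-D_ah_{bN}-D_bh_{aN})$ modulo terms of order zero. Here $a,b$ are tangential indices. Therefore
$$Bh=2\Pi^{ab}(D_Nh_{ab}-2D_ah_{bN})+(\text{order zero}).\tag{4.1}$$

We use three classical results. For $\xi\in T^*\Sigma$ and $\operatorname{Re}\lambda\ge0$ with $(\xi,\lambda)\ne0$, put $\rho=\sqrt{\lambda+|\xi|^2}$, with $\operatorname{Re}\rho>0$. Consider boundary operators $\mathcal B=(\mathcal B_0,\mathcal B_1)$ of orders 0 and 1, with as many components as the unknown. They satisfy the *complementing condition* if their frozen principal parts annihilate no nonzero $\hat he^{ix\cdot\xi-\rho r}$ on the half-space $r\ge0$. Let $\mathcal A$ be the connection Laplacian plus a smooth term of order zero.

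**(P)** (Solonnikov [So, Theorem 5.4]; see [Gi, §3] for manifolds.) Under the complementing condition, $(\partial_t-\mathcal A,\mathcal B):\mathbb E_T\to\mathbb L_T\times\mathbb B_T^0\times\mathbb B_T^1$ is an isomorphism. The inverse is bounded uniformly in $T$, as one sees by extending the data to $(0,2)$.

**(E)** (Elliptic theory; see [BdM, Gr].) Under the same condition, the problem $(\kappa-\mathcal A)h=0$, $\mathcal Bh=(f,0)$ is uniquely solvable for large $\kappa$. The solution operator is a Poisson operator. It is bounded $W_p^{1+s}(\Sigma)\to W_p^2(M)$ and $L^p(\Sigma)\to L^p(M)$. Following it by a differential boundary operator gives a classical pseudodifferential operator, whose principal symbol is computed from the half-space model.

**(M)** (Da Prato–Grisvard [DG].) Suppose $-K$ generates an analytic semigroup on a Banach space $X$, and let $X_s=(X,\operatorname{dom}K)_{s,p}$. For $e\in L^p(0,1;X_s)$, the solution of $\partial_tu+Ku=e$, $u(0)=0$ has $\partial_tu,Ku\in L^p(0,1;X_s)$, with the corresponding estimate.

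Take $\mathcal Bh=(h^\top,h(N,N),(\beta h)^\top)$. If $\hat h^\top=0$, the symbol of the last component is $\rho\hat h_{aN}-\frac i2\xi_a\hat h_{NN}$. So the complementing condition holds. Using (E), fix $\kappa$ and define $Pu$ and $K$ by
$$(\kappa-\Delta_L)Pu=0,\qquad \mathcal BPu=(0,u,0),\qquad K=BP.$$
Then $P:\mathbb U_T\to\mathbb E_T$ is uniformly bounded. In the half-space model with $u=e^{ix\cdot\xi}$ we have $\hat h^\top=0$, $\hat h_{NN}=1$ and $\hat h_{aN}=i\xi_a/(2|\xi|)$. By (4.1), $K$ has order one and principal symbol
$$\sigma_K(x,\xi)=2\,\Pi(\xi,\xi)/|\xi|.\tag{4.2}$$

**Lemma 2.** *Let $K$ be a classical scalar pseudodifferential operator of order one on $\Sigma$ with positive principal symbol. Then $\partial_t+K:\mathbb U_T\to\mathbb G_T$ is an isomorphism, with inverse bounded uniformly in $T\le1$.*

*Proof.* Choose a real symbol $k\ge c(1+|\xi|)$ equal to $\sigma_K$ for $|\xi|\ge1$. Choose a linear quantization with $\operatorname{Op}(1)=I$. For $\operatorname{Re}\lambda\ge1$ the symbols $q_\lambda=(\lambda+k)^{-1}$ lie in $S^{-1}_{1,0}$, and $|\lambda|q_\lambda$ is bounded in $S^0_{1,0}$.

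By the symbol calculus, $(\lambda+K)\operatorname{Op}(q_\lambda)-I$ and $\operatorname{Op}(q_\lambda)(\lambda+K)-I$ are $O(|\lambda|^{-1})$ as operators of order zero, hence also on $L^p$. So for large $\operatorname{Re}\lambda$, the map $\lambda+K:W^1_p\to L^p$ is invertible and $\|(\lambda+K)^{-1}\|_{L^p\to L^p}\le C/|\lambda|$. Thus $-K$ generates an analytic semigroup on $L^p(\Sigma)$.

Now apply (M), with $(L^p,W^1_p)_{s,p}=W^s_p$, and elliptic regularity for $K$. Extending $e$ by zero gives uniformity in $T$. ∎

For $0\le\theta\le1$, let $L_\theta$ be $L$ with $Bh$ replaced by $Ku+\theta B(h-Pu)$. Thus $L_1=L$.

**Lemma 3.** *Let $w=(h,V,u)\in\mathbb X_T$ and $L_\theta w=(y',e)$, where $e$ is the last component. Then*
$$\|V\|_{\mathbb E_T}+\|h-Pu\|_{\mathbb E_T}+\|\partial_tu+Ku-e\|_{\mathbb G_T}\le C\big(\|y'\|+\|e\|_{L^p(\Sigma\times(0,T))}+T^\delta\|w\|_{\mathbb X_T}\big).\tag{4.3}$$
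*No sign condition on $\Pi$ is needed, and $\Pi$ may be replaced in (4.1) by any smooth symmetric tensor.*

*Proof.* Write $y'=(y_1,\dots,y_5)$. By (P) with Dirichlet conditions, $\|V\|\le C\|y_2\|$. The tensor $k=h-Pu$ satisfies
$$(\partial_t-\Delta_L)k=y_1+P(\kappa u-\partial_tu),\qquad\mathcal Bk=(y_3,y_4,y_5).$$
Since $P$ is bounded on $L^p$ and $u(0)=0$, (P) gives $\|k\|_{\mathbb E_T}\le C(\|y'\|+\|\partial_tu\|_{L^p})$. The last equation is
$$\partial_tu+BPu-e=-\theta Bk+2\langle D_NV,N\rangle.\tag{4.4}$$
Applying the supremum bound in (3.1) to $Pu$, $k$ and $V$, we get $\|\partial_tu\|_{L^p}\le\|e\|_{L^p}+CT^\delta\|w\|$. This bounds the first two terms of (4.3). The third is bounded by them, by (4.4) and the trace estimate. ∎

**Proposition 4.** *If $\Pi(g_0)>0$, then $L:\mathbb X_T\to\mathbb Y_T$ is an isomorphism for all small $T$, with uniformly bounded inverse.*

*Proof.* Lemmas 2 and 3 give $\|w\|\le C\|L_\theta w\|+CT^\delta\|w\|$. For small $T$ the last term is absorbed, uniformly in $\theta$. The operator $L_0$ is onto: solve for $V$ by (P), then for $u$ by Lemma 2, then for $h$ by (P). The method of continuity finishes the proof. ∎

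## 5. Existence in Theorem A

**Step 1: solving (2.6).** Since the data are smooth, $\|\mathcal F(g_0,0)-y_\gamma\|_{\mathbb Y_T}\le CT^{1/p}$. By Proposition 4 and (3.2), the map
$$z\mapsto z-L^{-1}(\mathcal F(g_0,z)-y_\gamma)$$
is a contraction of the closed unit ball of $\mathbb X_T$ for every small $T$. So (2.6) has exactly one solution $z=(h,V,u)$ in that ball. Also $D_z\mathcal F(g_0,z)$ is invertible on $[0,T]$ and on all shorter intervals. In Steps 2–4 we write $g=g_0+h$.

**Step 2: regularity.** We use Angenent's parameter trick [Ang]. Let $X_1,\dots,X_m$ be smooth vector fields on $M$ tangent to $\Sigma$. Let $\Phi$ be the composition of their flows for times $\sigma_1,\dots,\sigma_m$. For $a=(\mu,\sigma)$ near $(1,0)$, put
$$g_0^a=\mu^{-1}\Phi^*g_0,\qquad\gamma^a(t)=\mu^{-1}\Phi^*\gamma(\mu t),\qquad z^a(t)=\Phi^*(\mu^{-1}h,\ \mu V,\ u)(\mu t).$$
The system is natural under diffeomorphisms and parabolic scaling. Hence $\mathcal F(g_0^a,z^a)=y_{\gamma^a}$ on $[0,T/2]$.

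The data depend smoothly on $a$, and $a\mapsto z^a\in\mathbb X_{T/2}$ is continuous. By the implicit function theorem, $a\mapsto z^a$ is smooth near $(1,0)$. Differentiate there, and rename $T/2$ as $T$. We get
$$t^j\partial_t^j\mathcal L_{X_1}\cdots\mathcal L_{X_m}(h,V)\in\mathbb E_T\qquad\text{for all }j,m\ge0.\tag{5.1}$$
With (2.2), the case $j=0$ shows that $g$ is smooth on $(M\setminus\Sigma)\times[0,T]$.

Now take boundary coordinates $(x',x^n)$ and $t>0$. By (5.1), $\partial_n^i\partial_t^j\partial_{x'}^\alpha g$ is continuous up to $\Sigma$ for $i\le1$ and all $j,\alpha$. Equation (2.2) expresses $\partial_n^2g$ as a smooth function of $x,g,\partial g,\partial_{x'}\partial g$ and $\partial_tg$. By induction, the same continuity holds for all $i$. The argument then applies to $V$, using $F_2=0$. So $g$ and $V$ are smooth on $M\times(0,T]$.

**Step 3: $V=W(g)$.** The field $Z=W(g)-V$ is continuous on $M\times[0,T]$ and vanishes at $t=0$. By (2.4) and $F_2=0$,
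$$\partial_tZ=\Delta_gZ+\operatorname{Ric}_g(Z)\qquad(t>0).$$
On $\Sigma$ we have $Z=W$, and this field is normal because $F_5=0$. Hence $\operatorname{div}^\top W=Hg(Z,\nu)$. Also $g^\top=\gamma$ and $u=\ell$. Comparing (2.5) with the last equation of (2.6) gives
$$g(\nabla_\nu Z,\nu)=Hg(Z,\nu),\qquad\text{so}\qquad g(\nabla_\nu Z,Z)=H|Z|^2\quad\text{on }\Sigma.$$

Put $f=|\operatorname{Ric}_g|+|\partial_tg|\in\mathbb L_T$. Integration by parts yields
$$\frac d{dt}\int_M|Z|^2\le-2\int_M|\nabla Z|^2+2\int_\Sigma H|Z|^2+C\int_Mf|Z|^2.$$
The last integral is at most $\|f\|_{L^n}\|Z\|_{L^{2n/(n-2)}}\|Z\|_{L^2}$. The metrics $g(t)$ are bounded in $C^1$, so the trace and Sobolev inequalities give
$$\frac d{dt}\|Z\|_{L^2}^2\le C\big(1+\|f(t)\|_{L^n}^2\big)\|Z\|_{L^2}^2.$$
The coefficient is integrable on $(0,T)$, so $Z=0$ by Gronwall's lemma. In particular $W\in\mathbb E_T$ and $W|_\Sigma=0$.

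**Step 4: $W\in L^1(0,T;W^3_p)$.** Below, $\varphi\ge1$ denotes a function in $L^p(0,T)$ that may increase from line to line. We have $\partial_t(g,W)\in\mathbb L_T$, and $t\partial_t(g,W)\in L^p(0,T;W^2_p)$ by (5.1). Interpolation gives
$$\|\partial_tg(t)\|_{W^1_p}+\|\partial_tW(t)\|_{W^1_p}\le t^{-1/2}\varphi(t).$$
By (5.1), all third space derivatives of $g$ and $W$ lie in $\mathbb L_T$, except possibly $\partial_n^3$ near $\Sigma$. Differentiating (2.2) in $x^n$ therefore gives $\|g(t)\|_{W^3_p}\le t^{-1/2}\varphi(t)$.

Equation (2.4) has the form
$$g^{ij}\partial_i\partial_jW=\partial_tW+Q_0+Q_1\cdot(\partial^2g,\partial_tg),$$
where the $Q_i$ are smooth functions of $(x,g,\partial g,W,\partial W)$. These arguments are bounded, so $\|Q_i(t)\|_{W^1_p}\le\varphi(t)$. Since $W^1_p(M)$ is an algebra, differentiating in $x^n$ gives $\|W(t)\|_{W^3_p}\le t^{-1/2}\varphi(t)^2$. This is integrable because $p>4$.

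**Step 5: removing the gauge.** From now on, denote the solution of (2.2) by $\bar g$. Call a family of diffeomorphisms $\psi_t$ of $M$ *admissible* if it fixes $\Sigma$ pointwise and
$$\psi\in C([0,T];C^2)\cap L^p(0,T;W^3_p),\qquad\partial_t\psi\in C([0,T];C^1).$$
By the chain rule, the inverse family is admissible and pullback preserves $W^{2,1}_p$. The usual formulas for the time derivative and the Ricci tensor of a pullback hold almost everywhere.

Solve
$$\partial_t\psi=-W(\bar g)\circ\psi,\qquad\psi_0=\mathrm{id}.\tag{5.2}$$
Since $W\in C([0,T];C^1)$ vanishes on $\Sigma$, this gives $C^1$ diffeomorphisms fixing $\Sigma$. They are the $C^1$ limits of the smooth flows that start from the identity at time $\varepsilon\downarrow0$.

Differentiate the equation of these smooth flows twice in space. Step 4, the embedding $W^3_p\subset C^2$ and Gronwall's lemma give a uniform $C^2$ bound. A third differentiation gives
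$$\tfrac d{dt}\|\partial^3\psi\|_{L^p}\le C\|\partial^3\psi\|_{L^p}+C\|W(t)\|_{W^3_p}.$$
So $\psi\in L^\infty(0,T;W^3_p)$. By interpolation $\psi\in C([0,T];C^2)$, and $\psi$ is admissible.

Therefore $g=\psi^*\bar g$ is a strong solution of (D). It is smooth on $(M\setminus\Sigma)\times[0,T]$, since $\bar g$ and $\psi$ are.

Put $\chi=\psi_T^{-1}$. Then $\psi_t\circ\chi$ is the flow of $-W$ that equals the identity at time $T$, so it is smooth on $M\times(0,T]$. Hence $\chi^*g=(\psi\circ\chi)^*\bar g$ is smooth there. Taking $T$ small, we also have $\Pi(g(t))>0$ on $[0,T]$. ∎

## 6. Uniqueness in Theorem A

The next proposition needs no hypothesis on $\Pi$. It adapts Hamilton's harmonic map argument [Ha2] to strong solutions.

**Proposition 5.** *Let $g$ be a strong solution of the Ricci flow with smooth initial metric $g_0$. After decreasing $T$, we have $g=\psi^*\bar g$, where:*

- *$\psi$ is admissible and satisfies (5.2);*
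- *$\bar g\in g_0+\mathbb E_T$ solves (2.2);*
- *$W(\bar g)$ lies in $\mathbb E_T$ and vanishes on $\Sigma$.*

*If $g$ solves (D), then $z=(\bar g-g_0,W(\bar g),\ell(\bar g)|_\Sigma)$ lies in $\mathbb X_T$ and solves (2.6).*

*Proof.* Extend $(M,g_0)$ to a closed manifold $\hat M$. Embed $\hat M$ isometrically in a Euclidean space, with second fundamental form $\mathrm{II}$. The harmonic map heat flow from $(M,g(t))$ to $\hat M$ is
$$\partial_t\psi=g^{ij}\big(D_iD_j\psi-\mathrm{II}_\psi(\partial_i\psi,\partial_j\psi)\big)-d\psi(W(g)).\tag{6.1}$$
We require $\psi$ to equal the inclusion at $t=0$ and on $\Sigma$.

The coefficients lie in $C^{2\delta,\delta}$. The right side vanishes at $t=0$, so the first compatibility condition holds. Schauder theory [LSU, Ch. IV, Theorem 5.2] and the standard contraction argument give a short-time solution in $C^{2+2\delta,1+\delta}$. It takes values in $\hat M$, as in [Ha1]. For small $t$ it is $C^1$-close to the inclusion and fixes $\Sigma$, so it is a diffeomorphism onto $M$.

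*The family $\psi$ is admissible.* For smooth families of metrics, (2.3) can be written
$$\partial_tW=\big(\beta_g(\partial_tg+2\operatorname{Ric}_g)\big)^\sharp-\dot g^{ij}S_{ij}.$$
Both sides depend continuously on $g\in W^{2,1}_p$ as distributions, because $(\beta_gk)^\sharp$ has the form $\partial(a(g)k)+b(g,\partial g)k$. For our solution we therefore get
$$\partial_tW(g)=2\operatorname{Ric}^{ij}S_{ij}\in\mathbb L_T .$$

Extend $g$ and $\psi$ to $t<0$ by their initial values; (6.1) still holds. Write $d_\varepsilon f(t)=(f(t)-f(t-\varepsilon))/\varepsilon$. The map $v=d_\varepsilon\psi$ is uniformly bounded and vanishes at $t=0$ and on $\Sigma$. It satisfies
$$|\partial_tv-g^{ij}D_iD_jv|\le C\big(|v|+|Dv|+|d_\varepsilon g|+|d_\varepsilon W(g)|\big).$$
The $L^p$ estimate [LSU, Ch. IV, Theorem 9.1] and interpolation bound $v$ in $\mathbb E_T$ independently of $\varepsilon$. Hence $\partial_t\psi\in\mathbb E_T$.

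Now (6.1) shows that $g^{ij}D_iD_j\psi\in L^p(0,T;W^1_p)$. The coefficients are bounded in $C^1$ and the boundary values are smooth. Elliptic regularity [GT, Theorem 9.19] gives $\psi\in L^p(0,T;W^3_p)$. So $\psi$ is admissible.

*The gauged metric.* Put $\bar g=(\psi^{-1})^*g\in g_0+\mathbb E_T$. The tension field of $\mathrm{id}:(M,\bar g)\to(M,g_0)$ is $-W(\bar g)$. So (6.1) is (5.2), and $\bar g$ solves (2.2). Moreover $W(\bar g)=-\partial_t\psi\circ\psi^{-1}$ lies in $\mathbb E_T$ and vanishes on $\Sigma$.

By interior Schauder theory, $\bar g$ is smooth in the interior for $t>0$. There (2.4) holds, which gives $F_2=0$. Also (2.5) holds on the level sets $\{r=\varepsilon\}$ for small $\varepsilon>0$.

*The boundary equation.* Suppose $g$ solves (D), so $\bar g^\top=\gamma$. Identify the level sets with $\Sigma$ by a collar, and let $\varepsilon\to0$ in (2.5), in the sense of distributions on $\Sigma\times(0,T)$.

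The fields $\bar g$ and $W$ and their first space derivatives converge uniformly. The remaining terms are $\partial_t\ell$, $\partial_t\log\det\bar g^\top$ and $R_{\bar g^\top}$. Each is a sum of uniformly convergent functions and first derivatives of such functions, so each converges too. Since $\operatorname{div}^\top W=0$ on $\Sigma$, the limit is the last equation of (2.6), with $u=\ell(\bar g)|_\Sigma$.

That equation shows $\partial_tu\in\mathbb G_T$. As $u\in\mathbb B^0_T$, we get $u\in\mathbb U_T$. The other boundary equations are immediate. ∎

Now assume $\Pi(g_0)>0$, and let $g,g'$ be strong solutions of (D). Proposition 5 gives two solutions of (2.6). On a short enough interval both have norm at most 1, so they coincide by Step 1 of §5. By (5.2) the diffeomorphisms coincide as well. Thus $g=g'$ for a short time.

Finally, let $g$ be the solution of §5, and suppose $g'=g$ on $[0,t_1]$ with $0<t_1<T$. Then $\chi^*g$ and $\chi^*g'$ are strong solutions that start at time $t_1$ from the same smooth metric, which has $\Pi>0$. They have the same boundary metrics, so they agree beyond $t_1$. Hence $g'=g$ on $[0,T]$. This proves Theorem A. ∎

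## 7. Proof of Theorem B

We combine Baire's theorem with oscillatory test functions in the spirit of Lax [La].

Let $\mathcal D$ be the space of data $(g_0,\gamma)$ in case 1 or case 2. It is an open subset of an affine Fréchet space, hence a Baire space. Define all norms using one fixed metric. Let $\mathcal D_j$ be the set of data for which (2.6) has a solution with $\|z\|_{\mathbb X_{1/j}}\le1$. By Proposition 5, all data admitting a strong solution lie in $\bigcup_j\mathcal D_j$. It suffices to show that each $\mathcal D_j$ is nowhere dense.

Suppose instead that $\overline{\mathcal D_j}$ contains a $C^m$-neighbourhood in $\mathcal D$ of some $(g_*,\gamma_*)$. We may take $m$ to be a positive multiple of 4.

**Step 1: a local estimate.** Choose a boundary chart $U$ with $\Pi(g_*)<0$ on $\overline U\cap\Sigma$, and let $x^1$ be a tangential coordinate. Choose a smooth negative definite tensor $\tilde\Pi$ on $\Sigma$ that equals $\Pi(g_*)$ on $U\cap\Sigma$. Let $L=D_z\mathcal F(g_*,0)$. Define $\tilde L$ and $\tilde K$ by putting $\tilde\Pi$ in (4.1).

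Let $w=(h,V,u)\in\mathbb X_T$ have compact support in $U\times[0,T)$. Then $\tilde Lw=Lw$ and $u(T)=0$. Reverse time and apply Lemma 2 to $-\tilde K$. This gives $\|u\|_{\mathbb U_T}\le C\|\partial_tu+\tilde Ku\|_{\mathbb G_T}$.

Lemma 3 now gives $\|w\|\le C\|Lw\|+CT^\delta\|w\|$. By (3.2) we can fix $T\le1/j$ so small that
$$\|w\|_{\mathbb X_T}\le C\|D_z\mathcal F(g_0,z)w\|_{\mathbb Y_T}\tag{7.1}$$
for all such $w$, all $\|z\|_{\mathbb X_T}<2$, and all $g_0$ close to $g_*$ in $C^2$. The same bound holds for averages of these operators.

**Step 2: oscillating data.** Fix a real $b\in C_c^\infty(U)$ with $b|_\Sigma\not\equiv0$. Let $a(t)=1-e^{-t}$ in case 1 and $a\equiv1$ in case 2. For large $\omega$ put
$$f_\omega=\omega^{-m-1-s}\,a(\omega t)\,b(x)\cos(\omega x^1).$$
The data $(e^{2f_\omega(\cdot,0)}g_*,\,e^{2f_\omega}\gamma_*)$ lie in $\overline{\mathcal D_j}$. Choose $(g_\omega,\gamma_\omega)\in\mathcal D_j$ within $\omega^{-2}$ of them in $C^{m+3}$. Let $z_\omega$ be a corresponding solution with $\|z_\omega\|_{\mathbb X_T}\le1$, and write $y_\omega=y_{\gamma_\omega}$.

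We have $\|f_\omega\|_{C^k}=O(\omega^{k-m-1-s})$, and
$$R_{e^{2f}\gamma}=e^{-2f}\big(R_\gamma-2(n-2)\Delta_\gamma f-(n-2)(n-3)|df|^2\big).$$
By interpolation, a function that is $O(\omega^{-s})$ in $C^0$ and $O(\omega^{1-s})$ in $C^1$ is bounded in $W^s_p$. Hence, locally in $U$:

- For $k<m$, $\partial_1^kg_\omega$ is bounded in $C^2$ and $\partial_1^ky_\omega$ is bounded in $\mathbb Y_T$.
- Both $g_\omega-g_*$ and $\omega^{-1}\partial_1^mg_\omega$ are $O(\omega^{-s})$ in $C^2$.
- In $\mathbb Y_T$ we have $\omega^{-1}\partial_1^my_\omega=(0,\dots,0,e_\omega)+O(\omega^{-s})$, where
$$e_\omega=4(n-2)\,\omega^{-s}\gamma_*^{11}\,a(\omega t)\,b\cos(\omega x^1)$$
is bounded in $\mathbb G_T$.

**Step 3: tangential derivatives of the solutions.** We claim that for $1\le k\le m$ and $\zeta\in C_c^\infty(U\times[0,T))$, we have $\zeta\partial_1^kz_\omega\in\mathbb X_T$ and
$$D_z\mathcal F\,(\zeta\partial_1^kz_\omega)=\zeta\partial_1^ky_\omega-\zeta\,D_{g_0}\mathcal F\,(\partial_1^kg_\omega)+O(1)\quad\text{in }\mathbb Y_T.\tag{7.2}$$
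The derivatives of $\mathcal F$ are taken at $(g_\omega,z_\omega)$. For $k<m$, the claim, (7.1) and Step 2 imply that $\zeta\partial_1^kz_\omega$ is bounded in $\mathbb X_T$ as $\omega\to\infty$.

We argue by induction, assuming these bounds at all orders below $k$ and for all cutoffs. In coordinates, $\mathcal F$ is a differential operator in $(g_0,z)$ with no explicit dependence on $x$. Apply $\partial_1^k$ to (2.6) and multiply by $\zeta$. Besides the terms displayed in (7.2), two kinds of terms appear.

The first kind are higher derivatives of $\mathcal F$ evaluated on $\partial_1^i(g_\omega,z_\omega)$ with $i<k$. They are bounded by Lemma 1 and the inductive hypothesis.

The second kind is the commutator $[D_z\mathcal F,\zeta]\,\partial_1^kz_\omega$. Write $\partial_1^kz_\omega=(h',V',u')$. The third and fourth components of the commutator vanish. The others are bounded by the local norms of

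- $(h',V')$ in $L^\infty$ and $D(h',V')$ in $\mathbb L_T$;
- $(h',V')|_\Sigma$ in $\mathbb B^1_T$ and $u'$ in $\mathbb G_T$.

By (3.1) and the definition of $\mathbb U_T$, these are controlled by $\|\zeta'\partial_1^{k-1}z_\omega\|_{\mathbb X_T}$ for a larger cutoff $\zeta'$.

To justify the computation, first replace the last $\partial_1$ by a difference quotient. When $k=1$, this replaces $D_z\mathcal F$ by its average along the segment from $(g_\omega,z_\omega)$ to its local translate. For fixed $\omega$, the same estimates and (7.1) bound the quotients in the reflexive space $\mathbb X_T$. Passing to the limit proves the claim.

Choose $\zeta=1$ on $\operatorname{supp}b\times[0,T/2]$, and set $w_\omega=\omega^{-1}\zeta\partial_1^mz_\omega$. By (7.1), (7.2) and Step 2, $w_\omega$ is bounded in $\mathbb X_T$.

Restrict to $[0,\tau]$, where $\tau=\omega^{-1}\log^2\omega$. Since $\omega^{-s}\le\tau^\delta$, (7.2) and (3.2) give
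$$\tilde Lw_\omega=Lw_\omega=(0,\dots,0,e_\omega)+O(\tau^\delta)\quad\text{in }\mathbb Y_\tau.$$
Let $u_\omega$ be the last component of $w_\omega$. As $\|e_\omega\|_{L^p}=O(\omega^{-s})$, Lemma 3 yields
$$\|\partial_tu_\omega+\tilde Ku_\omega-e_\omega\|_{\mathbb G_\tau}\le C\tau^\delta.\tag{7.3}$$
Since $u_\omega(0)=0$ and $\partial_tu_\omega$ is bounded in $\mathbb G_\tau$, we also have
$$\|u_\omega\|_{\mathbb G_\tau}\le C\tau,\qquad\|u_\omega(\tau)\|_{L^p}\le C.\tag{7.4}$$

**Step 4: the contradiction.** Put $q(x)=-\sigma_{\tilde K}(x,dx^1)$. By (4.2), $q\ge2c>0$ on $\Sigma\cap\operatorname{supp}b$. On $\Sigma$ define
$$\phi=b(x)\,e^{-\omega tq(x)}\,e^{i\omega x^1}.$$
Every spatial derivative of the amplitude $be^{-\omega tq}$ is $O(e^{-c\omega t})$.

The transpose $\tilde K^{\mathsf t}$ has the same principal symbol as $\tilde K$, because that symbol is even in $\xi$. Apply the standard expansion of a pseudodifferential operator on an oscillating function. The terms of order $\omega$ cancel in
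$$\phi':=-\partial_t\phi+\tilde K^{\mathsf t}\phi .$$
So $\phi'$ is also $e^{i\omega x^1}$ times an amplitude that is supported in $U$ and is $O(e^{-c\omega t})$ in $C^1(\Sigma)$, up to an error $O(\omega^{-\infty}e^{-c\omega t})$.

For amplitudes $b_1$ supported in the chart, integration by parts and interpolation give
$$\Big|\int_\Sigma v\,b_1e^{i\omega x^1}\Big|\le C\omega^{-s}\|b_1\|_{C^1}\|v\|_{W^s_p}.$$
Also $\|e^{-c\omega t}\|_{L^{p/(p-1)}(0,\infty)}=C\omega^{-s}$. Thus $\phi$ and $\phi'$ have norm $O(\omega^{-2s})$ in the dual of $\mathbb G_\tau$.

Because $u_\omega(0)=0$,
$$\int_0^\tau\!\!\int_\Sigma(\partial_tu_\omega+\tilde Ku_\omega)\phi=\int_\Sigma u_\omega(\tau)\phi(\tau)+\int_0^\tau\!\!\int_\Sigma u_\omega\phi'.$$
By (7.3) and (7.4),
$$\Big|\int_0^\tau\!\!\int_\Sigma e_\omega\phi\Big|\le C\omega^{-2s}\tau^\delta+Ce^{-c\log^2\omega}=o(\omega^{-1-s}).$$
The last step uses $\delta>1/p=1-s$.

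On the other hand, rescale time by $\omega$ and use the Riemann–Lebesgue lemma. This gives
$$\omega^{1+s}\int_0^\tau\!\!\int_\Sigma e_\omega\phi\ \longrightarrow\ 2(n-2)\int_\Sigma\gamma_*^{11}(x,0)\,b(x)^2\int_0^\infty a(t)e^{-tq(x)}\,dt\ >0.$$
This contradiction proves Theorem B. ∎

## 8. Proof of Theorem C

Keep $F_1$ and $F_2$, but now take $u\in\mathbb B^0_T$. Replace the boundary equations in (2.6) by
$$e^{-u}g^\top-g_0^\top=\gamma-\gamma(0),\qquad W(g)|_\Sigma=0,\qquad H_g-H_{g_0}=\eta-\eta(0),$$
with values in $\mathbb B^0_T\times\mathbb B^1_T\times\mathbb B^1_T$. By (P), $u$ is the trace of an element of $\mathbb E_T$ of comparable norm. So Lemma 1 holds with the same proof.

In the linearization, the trace of the first equation determines $u$ from $h$. The remaining conditions prescribe the trace-free part of $h^\top$, the form $\beta h$, and the linearized mean curvature. They satisfy the complementing condition [Gi, §3], as we now recall.

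Write $\hat h_{ab}=v\delta_{ab}$. The homogeneous symbol equations are
$$\begin{aligned}
2\rho\hat h_{aN}&=i\xi_a\big((n-3)v+\hat h_{NN}\big),\\
2i\xi^a\hat h_{aN}&=\rho\big((n-1)v-\hat h_{NN}\big),\\
2i\xi^a\hat h_{aN}&=\rho(n-1)v.
\end{aligned}$$
They give $\hat h_{NN}=0$ and $\big((n-1)\lambda+2(n-2)|\xi|^2\big)v=0$, so $\hat h=0$. By (P), the linearization is uniformly invertible, with no condition on $\Pi$.

Section 5 now applies, with two changes. In Step 2 the rescaled mean curvature is $\mu^{1/2}\Phi^*\eta(\mu t)$. In Step 3 we have $Z|_\Sigma=0$, so there is no boundary term. This proves existence and regularity.

For uniqueness, note that admissible diffeomorphisms preserve $g^\top$ and $H$. The first part of Proposition 5, together with (2.4), therefore turns any strong solution into a solution of the present system, with $u$ defined by $\bar g^\top=e^u\gamma$. The argument at the end of §6 then applies. When restarting at time $t_1$, multiply $\gamma$ by a time-independent smooth positive function so that $\gamma(t_1)=g(t_1)^\top$. ∎
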